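\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\QQbar}{\overline{\QQ}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Isotropic Subspaces of Bounded Height]{Isotropic Subspaces of Bounded Height\\ for Systems of Bilinear Forms}
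\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre conjecture for smooth varieties of $k$-dimensional subspaces isotropic for $R$ alternating or symmetric forms over $\QQ$, under a rank condition that is linear in $k$. This applies to bisymplectic Grassmannians and to varieties of linear spaces on intersections of quadrics.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth Fano variety over $\QQ$ whose rational points are Zariski dense. According to Manin's conjecture~\cite{FMT,BM}, the number of rational points of anticanonical height at most $B$ outside a suitable exceptional set should be asymptotic to $cB(\log B)^{\rk\Pic X-1}$. Peyre~\cite{Pey95,Pey03} predicted the value of $c$ in terms of a Tamagawa measure on the adelic points, for which the rational points should moreover equidistribute.

The conjecture is known for Grassmannians by work of Schmidt~\cite{Sch}, and for all generalized flag varieties by work of Franke, Manin, and Tschinkel~\cite{FMT}. In particular, it holds for the variety of $k$-dimensional subspaces that are isotropic for one nondegenerate alternating or symmetric form. With two or more forms, homogeneity is lost and the varieties have moduli. Two alternating forms define the \emph{bisymplectic Grassmannians}~\cite{Kuz,Ben}, while symmetric forms define the varieties of linear spaces on intersections of quadrics~\cite{Reid}.

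For $k=1$, the circle method applies~\cite{Bir,RM}. For larger $k$, it has been used by Dietmann and Harvey~\cite{DH} to count representations of quadratic forms by quadratic forms, and by Brandes~\cite{Bra1,Bra2,Bra3} to count tuples of vectors spanning a linear space on a hypersurface or an intersection of hypersurfaces. The number of variables in these results is at least of the order of the number of equations, so at least quadratic in $k$, whereas the varieties of isotropic subspaces are Fano from a linear bound on. Ordering subspaces by height causes a second difficulty: the vectors of a reduced basis can have arbitrarily different lengths, and subspaces containing a very short vector can accumulate.

\bigskip

We establish the conjecture for any number of forms with a number of variables linear in $k$. Let $k,R\ge 2$, and let $\omega_1,\dots,\omega_R$ be integral bilinear forms on $\ZZ^n$ with $\omega_i(y,x)=\eps_i\omega_i(x,y)$ for signs $\eps_i=\pm1$. Let $X\subset\Gr(k,n)$ be the scheme of $k$-dimensional subspaces on which all $\omega_i$ vanish, and put
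\[
 \rho=\min_{\beta\in\CC^R\setminus\{0\}}\rk(\beta_1\omega_1+\dots+\beta_R\omega_R),
 \qquad
 \iota=n-\sum_{i=1}^R(k+\eps_i).
\]
Let $V\subset X$ be the open set of subspaces with a basis $x_1,\dots,x_k$ such that the $Rk$ linear forms $\omega_i(x_a,\cdot)$ are linearly independent. This condition does not depend on the basis. The complement of $V$ has to be removed in general (Remark~\ref{rmk:acc}).

In Section~\ref{sec:torsor}, we describe $X$ by the $\GL_k$-torsor of bases and show that it is Fano of Picard number one and index $\iota$. Section~\ref{sec:measures} introduces the anticanonical height $H(\Lambda)=\det(\Lambda\cap\ZZ^n)^\iota$ and the Tamagawa measures $\tau_v$, which we lift to the torsor in the manner of Salberger~\cite{Sal}.

Section~\ref{sec:sums} bounds the exponential sums on the torsor in terms of the frequencies attached to one form at a time. The resulting majorant is integrated using the dissection by rational maximal isotropic subspaces that goes back to Siegel~\cite{Sie44} and Weil~\cite{Weil}; this is what keeps the dependence on $k$ linear. In Section~\ref{sec:count}, we fix the very short basis vectors, apply these estimates on their orthogonal lattice, and absorb the losses by the large number of short bases of a skew lattice. This yields an asymptotic formula for
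\[
 N_\Omega(B)=\#\{\Lambda\in V(\QQ)\cap\Omega\mid H(\Lambda)\le B\}.
\]
Here $\Omega=\prod_v\Omega_v$, where $\Omega_\infty\subset X(\RR)$ is a Borel set with boundary of measure zero, and $\Omega_p\subset X(\QQ_p)$ is compact and open, with equality for almost all $p$.

\begin{theorem}\label{thm:main}
Suppose that $X$ is smooth and that
\[
 \rho\ge 9R^3k.
\]
Then, as $B\to\infty$,
\[
 N_\Omega(B)=\frac1\iota\,\tau_\infty(\Omega_\infty)\prod_p\Bigl(1-\frac1p\Bigr)\tau_p(\Omega_p)\cdot B+o(B).
\]
In particular, Manin's conjecture holds for $X$ with Peyre's constant and with exceptional set $X\setminus V$, and the points of $V(\QQ)$ equidistribute.
\end{theorem}

The hypotheses hold for general forms of any prescribed signs when $n\ge 9R^3k+R$ (Remark~\ref{rmk:examples}). For fixed $R$, the order of growth in $k$ is best possible, since $\iota\le0$ for $n\le R(k-1)$. We do not reach the whole Fano range, however, and the factor $9R^3$ is not meant to be optimal.

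\section{The Torsor of Bases}\label{sec:torsor}

The hypotheses of Theorem~\ref{thm:main} are in force from now on. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the distance to the nearest integer, $\det$ for the covolume of a lattice in its span, and $e(y)=e^{2\pi iy}$. Implied constants may depend on $n$, $k$, and the forms. We fix the integers
\begin{equation}\label{eq:parameters}
 s=9R^2k,\qquad t=4R^2k,\qquad \sigma=\frac{t}{2R}=2Rk,\qquad K=3Rk.
\end{equation}

For $\kappa\ge1$ and a tuple $x=(x_1,\dots,x_\kappa)$ of vectors, let $F_\kappa(x)$ be the list of the values $\omega_i(x_a,x_b)$, where $a\le b$ if $\eps_i=1$ and $a<b$ if $\eps_i=-1$. It has
\[
 D_\kappa=\frac{\kappa}{2}\sum_{i=1}^R(\kappa+\eps_i)
\]
entries. Let $Y_\kappa\subset\bA^{n\kappa}$ be its zero scheme. We omit the index if $\kappa=k$; note that $nk-2D=k\iota$. The open set $Y^*\subset Y$ of matrices of rank $k$ is a $\GL_k$-torsor over $X$.

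We regard a frequency $\alpha\in\RR^{D_\kappa}$ as a tuple of upper triangular matrices $\alpha_1,\dots,\alpha_R$, with zero diagonal if $\eps_i=-1$, and set $\gamma_i=\alpha_i^T+\eps_i\alpha_i$. Then $\gamma_i^T=\eps_i\gamma_i$, and
\begin{equation}\label{eq:polar}
 \alpha\cdot\bigl(F_\kappa(x+h)-F_\kappa(x)-F_\kappa(h)\bigr)
 =\sum_{i=1}^R\sum_{a,b=1}^{\kappa}(\gamma_i)_{ba}\,\omega_i(h_a,x_b).
\end{equation}
The next lemma allows us to isolate one index $i$ in this sum.

\begin{lemma}\label{lem:separate}
There are subspaces $U,W_1,\dots,W_R\subset\QQ^n$ of dimension $s$ such that $\omega_i$ is a perfect pairing on $U\times W_i$ and $\omega_{i'}(U,W_i)=0$ for $i'\ne i$. Moreover, $V(\CC)\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $l<s$, and suppose that $u_1,\dots,u_l$ are vectors for which the forms $\omega_i(u_a,\cdot)$ span a space $E$ of dimension $Rl$. Call $u\in\CC^n$ bad if $\sum_i\beta_i\omega_i(u,\cdot)\in E$ for some $\beta\in\PP^{R-1}(\CC)$. The bad vectors form a closed set of dimension at most
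\[
 (R-1)+(n-\rho)+Rl,
\]
which is less than $n$ because $\rho\ge Rs$. We can thus successively choose $u_1,\dots,u_s\in\QQ^n$ such that the $Rs$ forms $\omega_i(u_a,\cdot)$ are independent. Choose $w_{i,b}\in\QQ^n$ with $\omega_{i'}(u_a,w_{i,b})=\delta_{ii'}\delta_{ab}$, and let $U$ and $W_i$ be spanned by the $u_a$ and the $w_{i,b}$, respectively.

For $l<k$, the vectors $u$ with $\omega_i(u,u)=\omega_i(u_a,u)=0$ for all $i$ and all $a\le l$ form a cone of dimension at least $n-R(l+1)$. As $\rho\ge2Rk$, they are not all bad. Choosing $u_1,\dots,u_k$ successively in these cones gives a point of $V(\CC)$.
\end{proof}

We fix such subspaces for the rest of the paper.

\begin{lemma}\label{lem:geometry}
The variety $X$ is geometrically irreducible of codimension $D$ in $\Gr(k,n)$, and $\Pic X_{\QQbar}$ is freely generated by the Pl\"ucker bundle $\cO(1)$. The map $F$ is a submersion at every point of $Y^*$.
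\end{lemma}

\begin{proof}
Let $\kappa\le k$, let $q$ be a power of a sufficiently large prime, and let $\psi$ be a nontrivial additive character of $\FF_q$. Then
\[
 \#Y_\kappa(\FF_q)=q^{-D_\kappa}\sum_{\alpha\in\FF_q^{D_\kappa}}\ \sum_{x\in\FF_q^{n\kappa}}\psi(\alpha\cdot F_\kappa(x)).
\]
For $\alpha\ne0$, put $r=\max_i\rk\gamma_i\ge1$. Restricting \eqref{eq:polar} to $U^\kappa\times W_i^\kappa$ shows that the quadratic form $\alpha\cdot F_\kappa$ has rank at least $sr$. The inner sum therefore has absolute value at most $q^{n\kappa-sr/2}$. At most $q^{2Rkr}$ frequencies have a given value of $r$, and $s/2\ge 2Rk+1$, so
\[
 \#Y_\kappa(\FF_q)=q^{n\kappa-D_\kappa}(1+O(q^{-1})).
\]
Every component has dimension at least $n\kappa-D_\kappa$. By the Lang--Weil estimate~\cite{LW}, almost all reductions of $Y_\kappa$, and hence $Y_\kappa$ itself, are geometrically irreducible of this dimension. As $Y^*$ is smooth, the assertions on irreducibility, on the codimension, and on $F$ follow.

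On $Y\setminus Y^*$, one of the vectors is a linear combination of the others. So this set has dimension at most $\dim Y_{k-1}+k-1$, and its codimension in $Y$ is at least $n-Rk-k+1\ge4$. A complete intersection that is regular in codimension three is locally factorial~\cite[Exp.~XI, Cor.~3.14]{SGA2}. Since $Y_{\QQbar}$ is a cone, its class group is trivial and its units are constant, and the same then holds for $Y^*_{\QQbar}$. By descent, line bundles on $X_{\QQbar}$ correspond to linearizations of the trivial bundle on $Y^*_{\QQbar}$, that is, to characters of $\GL_k$. These are the powers of the determinant.
\end{proof}

\begin{remark}\label{rmk:examples}
For general forms with given signs, $X$ is smooth, being the zero locus of a general section of a globally generated vector bundle. Matrices of corank greater than $R$ have codimension at least $R(R+1)/2>\dim\PP^{R-1}$ among symmetric, alternating, or arbitrary matrices, so $\rho\ge n-R$ for general forms.

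In particular, Theorem~\ref{thm:main} covers general bisymplectic Grassmannians with $n\ge72k+2$. It also covers the variety of $(k-1)$-planes on every smooth complete intersection of two quadrics in $\PP^{n-1}$ with $n\ge72k+1$: this variety is smooth~\cite{Reid}, and $\rho=n-1$.
\end{remark}

\section{Heights, Measures, and the Expected Constant}\label{sec:measures}

\subsection{An anticanonical height function}
By Lemma~\ref{lem:geometry}, the Leray form $\varpi=\mathrm{d}x/\mathrm{d}F$ is a nowhere vanishing form of top degree on $Y^*$. The substitution $x\mapsto xg$ with $g\in\GL_k$ multiplies $\mathrm{d}x$ by $(\det g)^n$, and it acts on the values of $\omega_i$ by a linear map of determinant $(\det g)^{k+\eps_i}$. Hence it multiplies $\varpi$ by $(\det g)^\iota$.

Write $\mathrm{d}^\times g=(\det g)^{-k}\prod\mathrm{d}g_{ab}$. In the trivialization given by a local section $x$ of the torsor, we get
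\begin{equation}\label{eq:leray}
 \varpi=(\det g)^\iota\,\mathrm{d}^\times g\wedge\eta_x
\end{equation}
for a local generator $\eta_x$ of the canonical bundle of $X$, and $\eta_{xg}=(\det g)^\iota\eta_x$. Thus $\eta_x\mapsto(x_1\wedge\dots\wedge x_k)^{\otimes\iota}$ identifies the canonical bundle with $\cO(-\iota)$. Since $\iota\ge \rho-R(k+1)>k$, the variety $X$ is Fano.

We metrize $\cO(-1)$ by the Euclidean norm of the Pl\"ucker vector at the real place and by its maximum norm at the finite places. The associated anticanonical height is $H(\Lambda)=\det(\Lambda\cap\ZZ^n)^\iota$.

\subsection{Tamagawa measures}
Peyre's measure on $X(\QQ_v)$ is locally given by $\tau_v=|\eta_x|_v/|x_1\wedge\dots\wedge x_k|_v^\iota$. Let $\nu_v=|\varpi|_v$. By \eqref{eq:leray}, we have
\begin{equation}\label{eq:fibre}
 \int_{Y^*(\QQ_v)}\Phi\dd\nu_v=\int_{X(\QQ_v)}\int_{\GL_k(\QQ_v)}\Phi(x_\Lambda g)\,|\det g|_v^\iota\,|\mathrm{d}^\times g|_v\dd\tau_v(\Lambda)
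\end{equation}
for measurable $\Phi\ge0$, where $x_\Lambda$ is any basis of $\Lambda$ whose Pl\"ucker vector has norm one.

\subsubsection*{Finite places}
Call a matrix in $\ZZ_p^{n\times k}$ \emph{primitive} if its reduction has rank $k$. By \eqref{eq:fibre}, the primitive matrices in $Y^*(\QQ_p)$ above $\Omega_p$ have measure
\begin{equation}\label{eq:p-volume}
 \tau_p(\Omega_p)\prod_{a=1}^k(1-p^{-a}).
\end{equation}

\subsubsection*{The real place}
The quotient $\cS=Y^*(\RR)/\GL_k(\ZZ)$ is the space of isotropic lattices of rank $k$ in $\RR^n$, and it inherits the measure $\nu_\infty$. By Minkowski's formula (see~\cite{Sie45}), the set of real $k\times k$ matrices with $|\det g|\le y$, taken modulo $\GL_k(\ZZ)$, has Lebesgue measure $\zeta(2)\cdots\zeta(k)y^k/k$. By \eqref{eq:fibre}, the lattices in $\cS$ with determinant at most $1$ and span in $\Omega_\infty$ therefore have measure
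\begin{equation}\label{eq:real-volume}
 \frac{\zeta(2)\cdots\zeta(k)}{\iota}\,\tau_\infty(\Omega_\infty).
\end{equation}

\subsection{The expected constant}
By Lemma~\ref{lem:geometry}, the Galois module $\Pic X_{\QQbar}$ is $\ZZ$, and the anticanonical class is $\iota$ times its ample generator. Hence no power of $\log B$ is expected, Peyre's effective cone constant is $1/\iota$, and the cohomological constant is $1$. The Tamagawa measure is $\tau=\tau_\infty\prod_p(1-1/p)\tau_p$, where the product converges absolutely~\cite{Pey95}.

Nonempty open sets of adelic points have positive measure, so the asymptotic formula in Theorem~\ref{thm:main} implies that $X(\QQ)$ is dense in $\prod_vX(\QQ_v)$. Peyre's constant is then $\iota^{-1}\tau(\prod_vX(\QQ_v))$. It thus remains to prove that formula.

\section{Exponential Sums}\label{sec:sums}

We freely use Minkowski's second theorem and the following standard facts on a lattice $\Gamma$ of rank $m$ with successive minima $\lambda_1\le\dots\le\lambda_m$ (see~\cite{Cas}). The number of points of $\Gamma$ of length at most $y$ is $\asymp\prod_l(1+y/\lambda_l)$, and hence $\gg y^m/\det\Gamma$. Every sublattice of rank $l$ has determinant $\gg\lambda_1\cdots\lambda_l$. If $a_r(m)$ denotes the number of sublattices of index $m$ in $\ZZ^r$, then
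\begin{equation}\label{eq:sublattices}
 \sum_{m\ge1}a_r(m)m^{-y}=\zeta(y)\zeta(y-1)\cdots\zeta(y-r+1)<\infty\qquad(y>r).
\end{equation}

In this section, let $1\le\kappa\le k$, let $P_1,\dots,P_\kappa\ge1$, and put $\Pi=P_1\cdots P_\kappa$. For a real $\kappa\times\kappa$ matrix $\gamma$, consider the lattice
\[
 \Gamma_\gamma=\Bigl\{\Bigl((z_a/P_a)_a,\ \bigl(P_b((\gamma z)_b-g_b)\bigr)_b\Bigr)\ \Big|\ z,g\in\ZZ^\kappa\Bigr\}\subset\RR^{2\kappa}
\]
of determinant one, and set
\[
 \vartheta(\gamma)=\Pi^{-1}\,\#\{v\in\Gamma_\gamma\mid |v|\le1\}.
\]
This function is periodic modulo integral matrices, and $\vartheta(\gamma)\ll1$.

\begin{lemma}\label{lem:weyl}
Let $L\subset\ZZ^n$ be a lattice of rank $l$, let $1\le i\le R$, and let $Z\ge1$. Suppose that $w_1,\dots,w_t\in L\cap W_i$ have length at most $Z$ and that the forms $\omega_i(\cdot,w_m)$ are linearly independent on $L\cap U$. Let $\Phi\in C_c^\infty(\RR^{n\kappa})$ be real valued, and let
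\[
 S(\alpha)=\sum_x\Phi\Bigl(\frac{x_1}{P_1},\dots,\frac{x_\kappa}{P_\kappa}\Bigr)e(\alpha\cdot F_\kappa(x)),
\]
where $x$ runs over a coset of $L^\kappa$ in $\ZZ^{n\kappa}$. Then
\[
 S(\alpha)\ll_\Phi\Pi^l\det(L\cap U)^{\kappa/2}Z^{\kappa t}\,\vartheta(\gamma_i)^{t/2}.
\]
\end{lemma}

\begin{proof}
Let $f(x)$ be the summand, and let $u=\rk(L\cap U)$. Let $\cH$ be the set of $h\in(L\cap U)^\kappa$ with $|h_a|\le P_a$ for all $a$, so that $\#\cH\gg\Pi^u\det(L\cap U)^{-\kappa}$. We have $\#\cH\cdot S(\alpha)=\sum_x\sum_{h\in\cH}f(x+h)$, and $O(\Pi^l)$ values of $x$ contribute. Cauchy's inequality gives
\begin{equation}\label{eq:cauchy}
 |S(\alpha)|^2\ll\frac{\Pi^l}{\#\cH}\sum_{h\in\cH-\cH}|S_h|,\qquad S_h=\sum_xf(x+h)\overline{f(x)}.
\end{equation}

For $1\le m\le t$, define $z^{(m)}\in\ZZ^\kappa$ by $z^{(m)}_a=\omega_i(h_a,w_m)$. The phase in $S_h$ is affine linear in $x$. By \eqref{eq:polar} and Lemma~\ref{lem:separate}, adding $w_m$ to $x_b$ changes it by $(\gamma_iz^{(m)})_b$. The $N$-th difference of the weight in $S_h$ along this shift is $O_N((Z/P_b)^N)$ and is supported on $O_N(\Pi^l)$ points. Summation by parts thus yields
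\[
 S_h\ll_N\Pi^l\bigl(1+Z^{-1}P_b\|(\gamma_iz^{(m)})_b\|\bigr)^{-N}
\]
for all $m$ and $b$. Taking $N=(2\kappa+1)t$, we obtain
\[
 S_h\ll\Pi^l\prod_{m=1}^t\Bigl(1+Z^{-1}\max_bP_b\|(\gamma_iz^{(m)})_b\|\Bigr)^{-2\kappa-1}.
\]

We have $z^{(m)}_a\ll ZP_a$. Given $z^{(1)},\dots,z^{(t)}$, each $h_a$ lies in an affine space of dimension $u-t$, which leaves $O(\Pi^{u-t})$ choices for $h$. Therefore
\[
 \sum_{h\in\cH-\cH}|S_h|\ll\Pi^{l+u-t}\Bigl(\sum_{v\in\Gamma_{\gamma_i}}(1+|v|/Z)^{-2\kappa-1}\Bigr)^t
 \ll\Pi^{l+u}\bigl(Z^{2\kappa}\vartheta(\gamma_i)\bigr)^t,
\]
because $\Gamma_{\gamma_i}$ has $O(y^{2\kappa}\Pi\vartheta(\gamma_i))$ points of length at most $y$ for every $y\ge1$. Inserting this into \eqref{eq:cauchy} completes the proof.
\end{proof}

To estimate $\vartheta$, equip $\RR^\kappa$ with the norm $|z|_P=(\sum_az_a^2/P_a^2)^{1/2}$. Its dual norm is $(\sum_bP_b^2g_b^2)^{1/2}$. For a subspace $A\subset\QQ^\kappa$, put $A_\ZZ=A\cap\ZZ^\kappa$, and let $A^\perp$ be the orthogonal complement for the standard scalar product. Let $\delta(A)$ be the determinant of $A^\perp_\ZZ$ for the dual norm. By duality, $A_\ZZ$ has determinant $\delta(A)/\Pi$ for $|\cdot|_P$.

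Call a bilinear form or a matrix \emph{$\eps$-symmetric} if transposition multiplies it by $\eps=\pm1$. For a rational $\eps$-symmetric form $\xi$ on $A$, let $m(\xi)$ be the index in $A_\ZZ$ of $\{z\in A_\ZZ\mid\xi(A_\ZZ,z)\subset\ZZ\}$. We identify $\gamma$ with the form $(z',z)\mapsto z'\cdot\gamma z$.

\begin{lemma}\label{lem:farey}
For every real $\eps$-symmetric matrix $\gamma$, there are a subspace $A\subset\QQ^\kappa$ and a rational $\eps$-symmetric form $\xi$ on $A$ such that
\[
 \vartheta(\gamma)\ll\delta(A)^{-2}\,m(\xi)^{-1}\det(1+\Xi^T\Xi)^{-1/2},
\]
where $\Xi$ is the matrix of $\gamma|_A-\xi$ in a basis of $A_\RR$ that is orthonormal for $|\cdot|_P$.
\end{lemma}

\begin{proof}
Consider the pairing $\langle(y_1,y_2),(y_1',y_2')\rangle=y_1\cdot y_2'-\eps\,y_1'\cdot y_2$ on $\RR^{2\kappa}$, whose matrix is orthogonal. In the coordinates $(z,g)$ on $\Gamma=\Gamma_\gamma$, it equals $\eps\,z'\cdot g-z\cdot g'$. So it is integral, unimodular, and split on $\Gamma$.

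Vectors of $\Gamma$ of length less than $1$ pair to zero. Let $\Delta$ be the intersection of their span with $\Gamma$. Then $\Pi\vartheta(\gamma)\asymp1/\det\Delta$. For $v\in\Gamma\setminus\Delta$, we have $\det(\Delta+\ZZ v)\gg\det\Delta$, so all nonzero vectors of the quotient lattice $\Gamma/\Delta$ have length $\gg1$.

The lattice $\Delta^0\subset\Gamma$ orthogonal to $\Delta$ for the pairing has the same determinant as $\Delta$, as $\Gamma$ is self-dual. Hence $\Delta^0/\Delta$ has determinant one and a basis of vectors of length $O(1)$. The Gram matrix of the pairing in this basis belongs to a finite set, and it is split over $\QQ$ by Witt's theorem. So $\Delta^0/\Delta$ has a primitive isotropic sublattice of half its rank with determinant $O(1)$. Its preimage is a primitive isotropic lattice $\Delta'\subset\Gamma$ of rank $\kappa$ with
\begin{equation}\label{eq:lagrangian}
 \vartheta(\gamma)\ll(\Pi\det\Delta')^{-1}.
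\end{equation}

Let $A$ be the projection of $\Delta'_\QQ$ to the coordinate $z$. By isotropy and a comparison of dimensions, the vectors of $\Delta'$ with $z=0$ are those with $g\in A^\perp_\ZZ$. They form a lattice of determinant $\delta(A)$. Setting $\xi(z',z)=z'\cdot g$ for $z'\in A$ and $(z,g)\in\Delta'_\QQ$ defines an $\eps$-symmetric form on $A$. As every integral linear form on $A_\ZZ$ extends to $\ZZ^\kappa$, the projection of $\Delta'$ is $\{z\in A_\ZZ\mid\xi(A_\ZZ,z)\subset\ZZ\}$, which has determinant $m(\xi)\delta(A)/\Pi$.

The quotient $\RR^\kappa/A^\perp_\RR$, taken with the dual norm, is isometric to the dual of $A_\RR$. Modulo its vectors with $z=0$, the lattice $\Delta'$ is thus the graph of $z\mapsto(\gamma|_A-\xi)(\cdot,z)$ over its projection. It follows that
\[
 \det\Delta'=\delta(A)\cdot\frac{m(\xi)\delta(A)}{\Pi}\cdot\det(1+\Xi^T\Xi)^{1/2},
\]
and we conclude by \eqref{eq:lagrangian}.
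\end{proof}

\begin{lemma}\label{lem:mean}
Let $y>2\kappa$, and suppose that $P_a^{2y-\kappa-1}\ge\Pi$ for all $a$. Then
\[
 \int\vartheta(\gamma)^y\dd\gamma\ll_y\Pi^{-\kappa-\eps},
\]
the integral being taken over the torus of real $\eps$-symmetric matrices modulo integral ones.
\end{lemma}

\begin{proof}
We bound $\vartheta(\gamma)^y$ by the sum, over all $A$ and $\xi$, of the $y$-th powers of the bounds in Lemma~\ref{lem:farey}. Fix $A$, of dimension $r$. Restriction maps our torus onto the corresponding torus for $A_\ZZ$ and preserves Haar measure. In the coordinates $\Xi$, the Haar measure of the latter is $(\delta(A)/\Pi)^{r+\eps}\dd\Xi$. After unfolding the sum over $\xi$, the contribution of $A$ is
\begin{equation}\label{eq:unfolded}
 \delta(A)^{-2y}\Bigl(\frac{\delta(A)}{\Pi}\Bigr)^{r+\eps}\sum_{\xi\bmod\ZZ}m(\xi)^{-y}\int\det(1+\Xi^T\Xi)^{-y/2}\dd\Xi.
\end{equation}

A class $\xi\bmod\ZZ$ is determined by a homomorphism $\ZZ^r\to(\QQ/\ZZ)^r$ whose kernel has index $m(\xi)$. So at most $a_r(m)m^r$ classes have $m(\xi)=m$, and the sum in \eqref{eq:unfolded} converges by \eqref{eq:sublattices}. In terms of the singular values $t_1,\dots,t_r$ of $\Xi$, the integrand is $\prod_l(1+t_l^2)^{-y/2}$. The Jacobian of polar coordinates on symmetric or alternating matrices is $\ll\prod_l(1+t_l)^r$, so the integral converges as well.

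Put $j=\kappa-r$. We have $\delta(A)\ge(\min_aP_a)^j\det A^\perp_\ZZ\ge1$, where the last determinant is the Euclidean one. By the hypothesis on the $P_a$, the expression \eqref{eq:unfolded} is
\[
 \ll\Pi^{-\kappa-\eps}\,\Pi^j\delta(A)^{-(2y-\kappa-1)}\le\Pi^{-\kappa-\eps}(\det A^\perp_\ZZ)^{-(2y-\kappa-1)}.
\]
There are $O(T^\kappa)$ primitive sublattices of $\ZZ^\kappa$ of determinant at most $T$~\cite{Sch}. As $2y-\kappa-1>\kappa$, the sum over $A$ converges.
\end{proof}

The map $\alpha\mapsto(\gamma_1,\dots,\gamma_R)$ is a surjective homomorphism of tori. Under the hypotheses of Lemma~\ref{lem:mean}, we therefore have
\begin{equation}\label{eq:mean}
 \int_{(\RR/\ZZ)^{D_\kappa}}\prod_{i=1}^R\vartheta(\gamma_i)^y\dd\alpha\ll_y\Pi^{-\sum_i(\kappa+\eps_i)}.
\end{equation}

\section{Rational Points on $V$}\label{sec:count}

For $\Lambda\in X(\QQ)$, we write $\det\Lambda$ and $\lambda_1(\Lambda)\le\dots\le\lambda_k(\Lambda)$ for the determinant and the successive minima of $\Lambda\cap\ZZ^n$. We begin with an upper bound that is valid for all shapes of this lattice.

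\begin{lemma}\label{lem:shape}
Let $1\le P_1\le\dots\le P_k$ and $T=P_1\cdots P_k$. The number of $\Lambda\in V(\QQ)$ with $P_a\le\lambda_a(\Lambda)<2P_a$ for all $a$ is
\[
 \ll\begin{cases}
  T^\iota P_1/P_k&\text{if }P_1\ge T^{1/K},\\
  T^{\iota-1/K}&\text{otherwise.}
 \end{cases}
\]
\end{lemma}

\begin{proof}
Let $M$ be the number of $x\in Y(\ZZ)$ that span a point of $V$ and satisfy $|x_a|\le2kP_a$ for all $a$. Let $\Lambda$ be one of the subspaces to be counted, and let $v_1,\dots,v_k$ be independent vectors attaining its minima. All tuples
\[
 x_b=v_b+\sum_{a<b}c_{ab}v_a\qquad(c_{ab}\in\ZZ,\ |c_{ab}|\le P_b/P_a)
\]
span $\Lambda$ and are counted by $M$. So the number of subspaces is at most
\begin{equation}\label{eq:bases}
 M\prod_{a<b}\frac{P_a}{P_b}.
\end{equation}

Let $j$ be the number of indices with $P_a<T^{1/K}$. Since $K\ge k$, we have $j<k$. Put
\[
 \kappa=k-j,\qquad \Pi_0=P_1\cdots P_j,\qquad\Pi=P_{j+1}\cdots P_k.
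\]
We fix $x_1,\dots,x_j$, which can be done in $O(\Pi_0^n)$ ways. The remaining vectors lie in
\[
 L=\{x\in\ZZ^n\mid\omega_i(x_a,x)=0\text{ for all $i$ and all }a\le j\}
\]
and form a zero of $F_\kappa$. By the definition of $V$, we may assume that $L$ has rank exactly $n-Rj$.

We check the hypothesis of Lemma~\ref{lem:weyl} for each $i$. The lattices $L\cap U$ and $L\cap W_i$ are cut out of $\ZZ^n\cap U$ and $\ZZ^n\cap W_i$ by $Rj$ integral linear forms, $R$ of norm $O(P_a)$ for each $a\le j$. Hence both have rank at least $s-Rj$ and determinant $O(\Pi_0^R)$. The minima of $L\cap W_i$ are at least $1$, so all but the last $t$ of them are $O(\Pi_0^{R/t})$. Vectors attaining these minima span a subspace of codimension at most $Rj+t$ in $W_i$. The pairing $\omega_i$ between $L\cap U$ and this subspace has rank at least $s-2Rj-t\ge t$, by \eqref{eq:parameters}. Among these vectors we can therefore choose $w_1,\dots,w_t$ as required, with $Z\ll\Pi_0^{R/t}$.

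Apply Lemma~\ref{lem:weyl} with the sizes $P_{j+1},\dots,P_k$ and a fixed weight $\Phi\ge0$ that is at least $1$ when all its arguments have length at most $2k$. Taking the geometric mean over $i$, we get
\[
 S(\alpha)\ll\Pi^{n-Rj}\,\Pi_0^{3R\kappa/2}\prod_{i=1}^R\vartheta(\gamma_i)^\sigma.
\]
We have $\sigma>2\kappa$ and $2\sigma-\kappa-1\ge K$, while $P_a^K\ge T\ge\Pi$ for $a>j$. Thus \eqref{eq:mean} applies with $y=\sigma$. Since $n-Rj-\sum_i(\kappa+\eps_i)=\iota$, the number of choices for $x_{j+1},\dots,x_k$ is at most $\int S(\alpha)\dd\alpha\ll\Pi^\iota\Pi_0^{3R\kappa/2}$. Hence
\[
 M\ll T^\iota\,\Pi_0^{n-\iota+3R\kappa/2}.
\]

If $j=0$, the assertion follows from \eqref{eq:bases}. If $j\ge1$, we keep only the factors with $a\le j<b$ in \eqref{eq:bases}. Their product is $\Pi_0^\kappa\Pi^{-j}=\Pi_0^kT^{-j}$. Moreover,
\[
 n-\iota+\frac{3R\kappa}{2}+k\le R(k+1)+\frac{3R(k-1)}{2}+k\le K-1.
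\]
As $\Pi_0\le T^{j/K}$, the number of subspaces is $\ll T^{\iota-j}\Pi_0^{K-1}\le T^{\iota-j/K}$.
\end{proof}

\begin{lemma}\label{lem:cusp}
For $T,J\ge1$, we have
\[
 \#\{\Lambda\in V(\QQ)\mid\det\Lambda\le T,\ \lambda_k(\Lambda)\ge J\lambda_1(\Lambda)\}\ll T^\iota J^{-1/2}+T^{\iota-1/(2K)}.
\]
In particular, $O(T^\iota)$ points of $V(\QQ)$ have determinant at most $T$.
\end{lemma}

\begin{proof}
We sum Lemma~\ref{lem:shape} over powers of two with $P_1\cdots P_k\ll T$ and $P_k/P_1\ge J/2$. There are $O((\log 2T)^k)$ such tuples, so those in the second case contribute $O(T^{\iota-1/(2K)})$. In the first case, fix the ratios $P_a/P_1$, and write $P_k/P_1=2^m$. The sum over $P_1$ is geometric and is $O(T^\iota2^{-m})$. There are at most $(m+1)^k$ systems of ratios for each $m$, and $\sum_{2^m\ge J/2}(m+1)^k2^{-m}\ll J^{-1/2}$.
\end{proof}

We next count points on the torsor whose vectors have comparable lengths. Let $\Phi_\infty\ge0$ be smooth and compactly supported on $\RR^{n\times k}$. For each prime $p$, let $\Phi_p\ge0$ be locally constant on $\ZZ_p^{n\times k}$, with $\Phi_p=1$ for almost all $p$. Assume that none of these functions is identically zero. For $\beta\in\RR^D$ and $a\in(\QQ_p/\ZZ_p)^D\subset(\QQ/\ZZ)^D$, put
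\[
 I_\infty(\beta)=\int\Phi_\infty(x)e(\beta\cdot F(x))\dd x,\qquad I_p(a)=\int\Phi_p(x)e(a\cdot F(x))\dd x,
\]
and set
\[
 \mu_\infty(\Phi_\infty)=\int I_\infty(\beta)\dd\beta,\qquad\mu_p(\Phi_p)=\sum_aI_p(a).
\]

\begin{lemma}\label{lem:circle}
These expressions and their product over all places converge absolutely, and as $P\to\infty$,
\[
 \sum_{x\in Y(\ZZ)}\Phi_\infty(x/P)\prod_p\Phi_p(x)=P^{k\iota}\Bigl(\prod_v\mu_v(\Phi_v)+o(1)\Bigr).
\]
If the support of $\Phi_v$ consists of matrices of rank $k$, then $\mu_v(\Phi_v)=\int\Phi_v\dd\nu_v$.
\end{lemma}

\begin{proof}
The sum is the integral over $(\RR/\ZZ)^D$ of
\[
 S(\alpha)=\sum_{x\in\ZZ^{n\times k}}\Phi_\infty(x/P)\prod_p\Phi_p(x)\,e(\alpha\cdot F(x)).
\]
The product over $p$ is periodic modulo some integer $q$. Apply Lemma~\ref{lem:weyl} to each residue class, with $\kappa=k$, all $P_a=P$, $L=q\ZZ^n$, and fixed independent vectors $w_m\in L\cap W_i$. This gives
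\begin{equation}\label{eq:majorant}
 S(\alpha)\ll P^{nk}\prod_{i=1}^R\vartheta(\gamma_i)^\sigma.
\end{equation}
Here \eqref{eq:mean} applies both with $y=\sigma$ and with $y=\sigma-1$. In particular, $\int|S(\alpha)|\dd\alpha\ll P^{k\iota}$.

Let $\mathfrak M(Q)$ be the set of $\alpha=a+\beta/P^2$, where $a\in(\QQ/\ZZ)^D$ has order at most $Q$ and $|\beta|\le Q$. For fixed $Q$ and large $P$, this representation is unique.

Let $\eta>0$, let $P$ be large in terms of $\eta$, and suppose that $\vartheta(\gamma_i)\ge\eta$. Every proper subspace $A\subset\QQ^k$ has $\delta(A)\ge P$, so Lemma~\ref{lem:farey} must hold with $A=\QQ^k$. It provides a rational matrix $\xi$ with denominator $O(1/\eta)$ and $P^2|\gamma_i-\xi|\ll1/\eta$. Consequently, if $Q$ is large in terms of $\eta$, every $\alpha\notin\mathfrak M(Q)$ has $\vartheta(\gamma_i)<\eta$ for some $i$. By \eqref{eq:majorant} and \eqref{eq:mean} with $y=\sigma-1$,
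\begin{equation}\label{eq:minor}
 \int_{\alpha\notin\mathfrak M(Q)}|S(\alpha)|\dd\alpha\ll\eta P^{k\iota}.
\end{equation}

Let $a_p$ be the $p$-primary part of $a$. Splitting $S$ into residue classes and passing to the limit in the Riemann sums shows that
\[
 P^{-nk}S(a+\beta/P^2)\longrightarrow I_\infty(\beta)\prod_pI_p(a_p)
\]
for fixed $a$, uniformly for $|\beta|\le Q$. Since $nk-2D=k\iota$, the bound for $\int|S|$ implies that
\[
 \int_{|\beta|\le Q}|I_\infty(\beta)|\dd\beta\ \sum_{\operatorname{ord}a\le Q}\ \prod_p|I_p(a_p)|\ll1
\]
uniformly in $Q$. Both factors are positive and nondecreasing in $Q$, so both are bounded. This proves the absolute convergence. The asymptotic formula follows from \eqref{eq:minor} on letting first $P$ and then $Q$ tend to infinity.

Finally, $I_v$ is the Fourier transform of the push-forward of $\Phi_v\dd x$ under $F$. As it is integrable, this measure has a continuous density, whose value at $0$ is $\mu_v(\Phi_v)$. If $\Phi_v$ is supported on matrices of rank $k$, then $F$ is a submersion at its zeros in the support, by Lemma~\ref{lem:geometry}. The density at $0$ is then the integral of $\Phi_v$ against the Leray measure.
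\end{proof}

\begin{proposition}
We have $N_\Omega(B)=\iota^{-1}\tau(\Omega)B+o(B)$.
\end{proposition}

\begin{proof}
We may assume that no $\Omega_p$ is empty. Put $T=B^{1/\iota}$ and $P=T^{1/k}$. Let $p_0$ be so large that $\Omega_p=X(\QQ_p)$ for $p>p_0$, and take $\Phi_p=1$ for these primes. For $p\le p_0$, write $\Omega_p$ as the intersection of $X(\QQ_p)$ with a compact open subset of the Grassmannian. Let $\Phi_p$ be the indicator function of the primitive matrices whose span lies in that subset. All $\Phi_p$ are invariant under $\GL_k(\ZZ)$. By Lemma~\ref{lem:circle} and \eqref{eq:p-volume},
\begin{equation}\label{eq:finite-limit}
 c(p_0):=\prod_p\mu_p(\Phi_p)\longrightarrow\frac{1}{\zeta(2)\cdots\zeta(k)}\prod_p\Bigl(1-\frac1p\Bigr)\tau_p(\Omega_p)\qquad(p_0\to\infty).
\end{equation}

Call an isotropic lattice $\Gamma\subset\ZZ^n$ of rank $k$ \emph{admissible} if its span lies in every $\Omega_p$ and its index in its saturation has no prime factor $p\le p_0$. Its bases are exactly the $x\in Y(\ZZ)$ of rank $k$ with $\prod_p\Phi_p(x)=1$.

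By approximation from above and below, Lemma~\ref{lem:circle} extends to continuous compactly supported functions on $Y^*(\RR)$. Every such function on $\cS$ is obtained from one on $Y^*(\RR)$ by summing over $\GL_k(\ZZ)$. It follows that
\begin{equation}\label{eq:compact}
 \#\{\Gamma\text{ admissible}\mid P^{-1}\Gamma\in E\}=\bigl(c(p_0)\nu_\infty(E)+o(1)\bigr)B
\end{equation}
for every relatively compact Borel set $E\subset\cS$ with boundary of measure zero.

We apply this to the set $E_J$ of lattices with
\[
 1/J\le\det\le1,\qquad\lambda_k\le J\lambda_1,
\]
and span in $\Omega_\infty\cap V(\RR)$. It is relatively compact by Mahler's criterion. By Lemmas~\ref{lem:separate} and~\ref{lem:geometry}, $X\setminus V$ is a proper closed subset of the irreducible smooth variety $X$, so its real points have measure zero. Hence the boundary of $E_J$ has measure zero for all but countably many $J$. As $J\to\infty$, the measure of $E_J$ tends to \eqref{eq:real-volume}.

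The count \eqref{eq:compact} for $E_J$ differs from $N_\Omega(B)$ in two ways. First, it includes lattices of index $m>p_0$ in their saturation. By Lemma~\ref{lem:cusp}, their number is
\[
 \ll B\sum_{m>p_0}a_k(m)m^{-\iota},
\]
and this sum tends to $0$ as $p_0\to\infty$, by \eqref{eq:sublattices} and $\iota>k$. Second, it omits the subspaces with $\det\Lambda<T/J$ or $\lambda_k(\Lambda)>J\lambda_1(\Lambda)$. By Lemma~\ref{lem:cusp}, there are $O(BJ^{-1/2})+o(B)$ of these.

Now let $B\to\infty$, and then $J,p_0\to\infty$. The zeta values in \eqref{eq:real-volume} and \eqref{eq:finite-limit} cancel, and we obtain the assertion. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}\label{rmk:acc}
The asymptotic formula can fail if $V$ is replaced by $X$. Let $n=2m\ge72k+2$, and consider the bisymplectic Grassmannian defined by
\[
 \omega_1=\sum_{l=1}^mp_l\wedge q_l,\qquad\omega_2=\sum_{l=1}^mc_l\,p_l\wedge q_l,
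\]
where $p_l,q_l$ are the coordinates and the $c_l$ are general integers. Let $v$ be the coordinate vector belonging to $p_1$. For every isotropic subspace $\Lambda'$ of dimension $k-1$ in $\{p_1=q_1=0\}$, the subspace $\QQ v\oplus\Lambda'$ is isotropic and has the same determinant as $\Lambda'$. It lies outside $V$, because $\omega_2(v,\cdot)=c_1\omega_1(v,\cdot)$.

The variety of such $\Lambda'$ has rational points and index $(n-2)-2(k-2)=\iota$. By Theorem~\ref{thm:main} if $k\ge3$, and by counting primitive vectors if $k=2$, it contributes $\gg B$ further points of height at most $B$.
\end{remark}

\end{document}
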